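# Minimal spanning forests in high dimensions: transitions every six dimensions, and the Poisson forest

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the trees of the high-dimensional minimal spanning forest are arranged. On the nearest-neighbour lattice for $d\ge11$, and on sufficiently spread-out lattices for $d\ge7$, the adjacency graph of the trees has diameter $\lfloor (d-1)/6\rfloor$, provided $d\ne12$. For $d=12$ the diameter is 1 or 2. We also prove that the Euclidean minimal spanning forest of a Poisson process has infinitely many trees in all sufficiently high dimensions.

## 1. Introduction

Given distinct edge labels, the *invasion* from a vertex repeatedly accepts the lightest edge leaving the set visited so far. The *minimal spanning forest* is the union of the invasion trees of all vertices. Two vertices lie in the same tree if and only if their invasions meet [LPS, Propositions 3.3–3.4]. We study two models.

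- **Poisson model.** The vertices form a homogeneous Poisson process in $\mathbb R^d$, and the labels are Euclidean distances.
- **Lattice model.** The graph $G$ has vertex set $\mathbb Z^d$ and edges $\{x,y\}$ with $0<\|x-y\|_1\le L$. The labels are independent and uniform on $[0,1]$.

### Previous results

Aldous and Steele [AS] left open whether the Poisson forest is a single tree. Alexander [Al] proved that it is for $d=2$. Ferrari, Landim and Thorisson [FLT, §6] discuss it as a candidate for ordering the Poisson points in one succession line without choosing a direction.

Newman and Stein [NS] predicted that the lattice forest disconnects above dimension eight, and Jackson and Read [JR] predicted six. The best known result is due to Bai, Gu and Peres [BGP]. They assume that $d>6$ and that critical percolation on $G$ satisfies
$$\tau_{p_c}(x):=\mathbb P_{p_c}(0\leftrightarrow x)\asymp(1+|x|)^{2-d}.\tag{MF}$$
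This holds for $L=1$, $d\ge11$, and for $d\ge7$ with $L$ large [Ha, FH, HHS]. They prove that the lattice forest has infinitely many trees, and that $0$ and $x$ lie in the same tree with probability of order $|x|^{6-d}$.

Let $\mathcal N(x,y)$ be the least number of non-forest edges on a path in $G$ from $x$ to $y$. Its supremum is the diameter of the adjacency graph of the trees. For the *uniform* spanning forest, Benjamini, Kesten, Peres and Schramm [BKPS] proved that this diameter is $\lfloor(d-1)/4\rfloor$. They noted that the tools for minimal forests were not sharp enough for such questions. To my knowledge, even finiteness of the diameter was unknown for the minimal forest.

### New results

**Theorem 1.** *Assume $d>6$ and (MF). If $d\neq12$, then almost surely*
$$\max_{x,y}\mathcal N(x,y)=\Big\lfloor\frac{d-1}{6}\Big\rfloor .$$
*If $d=12$, the maximum is 1 or 2. In all cases, for every integer $j\ge1$ with $6j<d$,*
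$$\mathbb P(\mathcal N(0,x)<j)\le|x|^{6j-d+o(1)}.\tag{1}$$

For example, on the nearest-neighbour lattice $\mathbb Z^{11}$ there are infinitely many trees, and every two of them are adjacent. The diameter is 2 for $13\le d\le18$, it is 3 for $19\le d\le24$, and so on.

**Theorem 2.** *For all sufficiently large $d$, the Poisson minimal spanning forest almost surely has infinitely many trees.*

Thus the question of Aldous and Steele has a negative answer in high dimensions. I do not decide the case $d=12$ of Theorem 1, where I expect the value 1, and I do not identify the threshold dimension in Theorem 2.

### Method and credit

Sections 3–4 bound invasions conditionally on other trees and prove (1). Section 5, the main step, constructs a chain of $\lceil d/6\rceil$ trees between any two given trees. Section 6 treats the Poisson model.

Energy estimates, the decomposition of an invasion into critical clusters, and merging through a common critical cluster also appear in [BGP]. The role of the first edge of contact goes back to [JR]. We need different conditional estimates from those of [BGP], so we prove them here. We also use a recursion from [KN1], the sprinkling argument of [Hu] (see also [DERST]), and entropy comparisons in the spirit of [DM].

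## 2. Preliminaries

Sections 2–5 concern the lattice model under (MF). Let $\Delta$ be the degree of $G$, $|\cdot|$ the sup norm, and $B(z,r)$ its balls. The letter $N$ ranges over powers of two. Put
$$\langle x\rangle=1+|x|,\qquad k_j(x)=\langle x\rangle^{j-d},\qquad \phi_A=k_2*1_A,\qquad \mathcal E(A)=\sum_{a\in A}\phi_A(a).$$
We use $k_i*k_j\lesssim k_{i+j}$ for $i,j>0$ with $i+j<d$, and
$$k_2(a-z)k_2(z-b)\lesssim k_2(a-b)\,[k_2(a-z)+k_2(z-b)].\tag{2}$$

An edge is *$p$-open* if its label is at most $p$, and *open* if it is $p_c$-open. Write $\theta$ for the percolation probability and $\chi$ for the mean cluster size. Besides the BK inequality, we use the following known consequences of (MF).

- **(P1)** $\theta(p_c)=0$, $\theta(p_c+\varepsilon)\gtrsim\varepsilon$, and $\chi(p_c-\varepsilon)\lesssim1/\varepsilon$. See [HH].
- **(P2)** For $0\le\varepsilon\le p_c/2$, the $(p_c-\varepsilon)$-cluster of $0$ reaches distance $r$ with probability $\lesssim r^{-2}e^{-cr\sqrt\varepsilon}$ [HMS].
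- **(P3)** Some critical cluster has more than $sr^4$ points in $B(0,r)$ with probability $\lesssim r^de^{-cs}$ [Ai; KN2, Lemma 4.4].

**Lemma 2.1.** *Let $A$ be finite.*

*(a) If $\mathcal E(A)\le M|A|$, there is $A_*\subset A$ with $|A_*|\ge|A|/2$ and $\sup\phi_{A_*}\lesssim M$.*

*(b) $\sup\,(k_4*1_A)\lesssim\mathcal E(A)^{4/9}$.*

*Proof.* For (a), keep the points where $\phi_A\le2M$. If $a_0\in A_*$ is nearest to $z$, then $|a_0-a|\le2|z-a|$ for all $a\in A_*$. Hence $\phi_{A_*}(z)\lesssim\phi_A(a_0)$.

For (b), note that $|A\cap B(z,r)|^2r^{2-d}\lesssim\mathcal E(A)$. Since $d\ge7$, the dyadic shell of radius $r$ contributes $\lesssim\min(r^4,r^{-1/2}\mathcal E(A)^{1/2})$. Sum over $r$. ∎

Fix $\varepsilon_0=\frac12\min(p_c,1-p_c)$.

**Lemma 2.2.** *For $q=p_c+\varepsilon$ with $0\le\varepsilon\le\varepsilon_0$, the cluster $\mathcal C$ of the origin satisfies*
$$\mathbb P_q(|\mathcal C|\ge s)\lesssim\varepsilon+s^{-1/2},\qquad \tau_q(x)\lesssim k_2(x)+\varepsilon^2 .$$

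*Proof.* We may assume $\varepsilon>0$. Put $p=p_c-\varepsilon$. Explore $\mathcal C$ until it is exhausted or $s$ vertices are found. The relative entropy of this exploration under $\mathbb P_p$ with respect to $\mathbb P_q$ is $\lesssim\varepsilon^2\chi(p)\lesssim\varepsilon$. Relative entropy dominates squared Hellinger distance, so
$$\mathbb P_q(|\mathcal C|\ge s)\lesssim\mathbb P_p(|\mathcal C|\ge s)+\varepsilon\lesssim(\varepsilon s)^{-1}+\varepsilon.$$
This proves the first bound for $s\ge\varepsilon^{-2}$. Monotonicity in $\varepsilon$ gives the other cases.

Let $\Gamma(r)$ be the supremum, over subgraphs and starting vertices, of the probability that the $q$-cluster reaches intrinsic distance $r$. Let $\delta\le1$. If the cluster reaches $3r$ and has fewer than $\delta r^2$ vertices, some level in $[r,2r]$ has at most $\delta r$ vertices. Conditioning on the first such level gives
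$$\Gamma(3r)\le C(\varepsilon+\delta^{-1/2}r^{-1})+\delta r\,\Gamma(r)^2.$$
Take $\delta=1/(6M)$ with $M$ a large constant. For $r\le1/\varepsilon$, the bound $r\Gamma(r)\le M$ then implies $3r\Gamma(3r)\le M$. So $\Gamma(r)\lesssim\varepsilon$ for some integer $r\asymp1/\varepsilon$.

By thinning, the probability of a connection from $0$ to $x$ of length at most $2r$ is at most $(q/p_c)^{2r}\tau_{p_c}(x)\lesssim k_2(x)$. If the intrinsic distance is finite and larger, explore to distance $r$ from $0$, and then from $x$ in the remaining graph. This case has probability at most $\Gamma(r)^2$. ∎

## 3. The scales of one invasion

Let $x_1,x_2,\dots$ be the invaded vertices, let $A_n=\{x_1,\dots,x_n\}$, and let $\ell_n$ be the label accepted at step $n\ge2$. Reveal the labels at a vertex only after it is invaded. The revealed labels then form an i.i.d. sequence. When $x_n$ is chosen, the edges not touching $A_{n-1}$ are still unrevealed.

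Step $n$ is a *$p$-launch* if $n=1$ or $\ell_n>p$. At such a step all edges leaving $A_{n-1}$ are $p$-closed. The $p$-cluster of $x_n$ is therefore conditionally dominated by an ordinary $p$-cluster. The invasion exhausts it before the next $p$-launch.

Let $m_N(p)$ count the $p$-launches up to step $N$. A *launch* is a $p_c$-launch, and $m_N=m_N(p_c)$. Put
$$\lambda_N=\max_{N<n\le2N}(\ell_n-p_c)_+ .$$

**Lemma 3.1.** *For $M,t\ge1$,*
$$\mathbb P\big(\lambda_N>tN^{-1/2},\ \mathcal E(A_{2N})\le MN\big)\lesssim M^2e^{-ct/\sqrt M}.$$

*Proof.* We may assume $2\sqrt M\le t<\sqrt N$. Put $\delta=\varepsilon_0\sqrt{M/N}$, $q=p_c+\delta$ and $q'=p_c+tN^{-1/2}$. Let $\sigma$ be the first $n\ge N$ with $\ell_{n+1}>q'$. It suffices to bound the probability of
$$E=\{\sigma<2N,\ \mathcal E(A_\sigma)\le MN\}.$$

Fix a possible value $A$ of $A_\sigma$ on $E$. Let $\Psi(A)$ count the edges leaving $A$ whose outer end lies in an infinite $q$-cluster of $G\setminus A$. Split an infinite $q$-open path from $a\in A_*$ at its last exit from $A$, and sum over $a$. BK gives
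$$\theta(q)|A_*|\le\mathbb E\Psi(A)\,\sup_z\sum_{a\in A_*}\tau_q(a-z)\lesssim(M+\delta^2N)\,\mathbb E\Psi(A).$$
Thus $\mathbb E\Psi(A)\gtrsim\sqrt{N/M}$.

Two vertices $u,v$ both lie in infinite $q$-clusters with probability at most $\theta(q)^2+\tau_q(u-v)$. Hence $\mathbb E\Psi(A)^2\lesssim MN$. By Paley–Zygmund, $\mathbb P(\Psi(A)\ge s)\gtrsim M^{-2}$ for $s=c\sqrt{N/M}$. The event $\{A_\sigma=A\}$ depends only on edges touching $A$, so
$$\mathbb P(E,\ \Psi(A_\sigma)\ge s)\gtrsim M^{-2}\,\mathbb P(E).$$

Let $\mathcal I$ be the union of the infinite $q$-clusters. On the event on the left, $A_\sigma$ avoids $\mathcal I$. It therefore equals the invasion in $G\setminus\mathcal I$, stopped at the first $n\ge N$ at which no $q'$-open edge is available. At least $s$ edges join this set to $\mathcal I$, and all have labels above $q'$.

Condition on the $q$-open configuration and on the labels in $G\setminus\mathcal I$. This determines the stopped invasion. The labels of the edges joining it to $\mathcal I$ remain independent and uniform on $(q,1]$. So the left side is at most $e^{-(q'-q)s}\le e^{-ct/\sqrt M}$. ∎

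Write $X_N\prec a_N$ if, for every $\eta>0$, the probability $\mathbb P(X_N>N^\eta a_N)$ decays faster than every power of $N$. Define
$$\xi_N=\max\Big\{\sqrt N\lambda_N,\ \frac{m_{2N}}{\sqrt N},\ \frac{\mathcal E(A_{2N})}N,\ \max_{n\le2N}\frac{|x_n-x_1|}{N^{1/4}}\Big\}.$$
Let $\mathcal E^p_\times(A_N)$ be the part of $\mathcal E(A_N)$ coming from pairs in different $p$-clusters.

**Proposition 3.2.** *We have $\xi_N\prec1$, and $\mathbb P(\xi_N>t)\lesssim t^{-c}$ uniformly in $N$. If $0\le p_c-p\lesssim N^{-1/2}$, then*
$$\mathbb E\,\mathcal E^p_\times(A_N)\le N^{17/18+o(1)}.\tag{3}$$

*Proof.* **Step 1: a bootstrap.** Suppose that $\lambda_N\prec N^{-1/2+\beta}$ for some $\beta\ge0$. This is trivially true for $\beta=1/2$.

The number of launches in $(N',2N']$ is at most the number of the first $2\Delta N'$ revealed labels that lie in $(p_c,p_c+\lambda_{N'}]$. Use binomial tail bounds for $N'\ge\sqrt N$ and the trivial bound for smaller $N'$. This gives $m_N\prec N^{1/2+\beta}$.

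At a $p$-launch $n$ with $p\le p_c$, consider the sum of $\phi_{A_{n-1}}$ over the new cluster. By Lemma 2.1(b), its conditional mean is
$$\lesssim(k_4*1_{A_{n-1}})(x_n)\lesssim\mathcal E(A_{n-1})^{4/9}.\tag{4}$$

By (P3) and a union bound, $\phi_{\mathcal C\cap A_N}(a)\prec1$ simultaneously for all critical clusters $\mathcal C$ and all $a\in A_N$. So pairs within a common critical cluster contribute $\prec N$ to $\mathcal E(A_N)$. Each single launch also contributes $\prec N$ to $\mathcal E_\times^{p_c}(A_N)$.

For adapted variables $0\le X_i\le b$, the inequality $e^x\le1+2x$ on $[0,1]$ gives
$$\mathbb P\Big(\sum X_i>2\sum\mathbb E[X_i\mid\text{past}]+bs\Big)\le e^{-s}.$$
Apply this to the contributions of the launches, truncated at $N^{1+\eta}$. Outside an event of superpolynomially small probability,
$$\mathcal E(A_N)\lesssim N^{1+2\eta}+m_N\,\mathcal E(A_N)^{4/9}.$$
Hence $\mathcal E(A_N)\prec N^{1+2\beta'}$, where $\beta'=\max(0,\,0.9\beta-0.05)$. Lemma 3.1 now gives $\lambda_N\prec N^{-1/2+\beta'}$. After finitely many rounds,
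$$\lambda_N\prec N^{-1/2},\qquad m_N\prec\sqrt N,\qquad \mathcal E(A_N)\prec N.$$

The difference $m_N(p)-m_N$ is dominated by a binomial variable with parameters $\Delta N$ and $p_c-p$. By (4), $\mathbb E\,\mathcal E^p_\times(A_N)\lesssim\mathbb E[m_N(p)\,\mathcal E(A_N)^{4/9}]$. This proves (3).

**Step 2: tightness.** Let $a,b\in A_N$ lie in one critical cluster, and let $x_n$ be their last common ancestor in the invasion tree. There are edge-disjoint open paths from $x_n$ to $a$ and to $b$ that avoid $A_{n-1}$. By BK, such pairs contribute at most
$$N\sum_{a,b}\tau_{p_c}(a)\tau_{p_c}(b)k_2(a-b)\lesssim N$$
to the expected energy. With (3), this gives $\mathbb E\,\mathcal E(A_N)\lesssim N$. Lemma 3.1 with $M=t$ then gives $\mathbb P(\sqrt N\lambda_N>t)\lesssim1/t$.

So, except with probability $O(1/t)$, we have $\sqrt{N'}\lambda_{N'}\le t(N/N')^{1/4}$ for all $N'\le N$. On that event the count in Step 1 bounds $m_{2N}$ by a variable of mean $O(t\sqrt N)$. Thus $\mathbb P(m_{2N}>t^2\sqrt N)\lesssim1/t$.

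**Step 3: the radius.** We claim that for $t\ge1$,
$$\mathbb P\Big(\sqrt N\lambda_N\le t,\ \ m_{2N}\le t\sqrt N,\ \max_{N<n\le2N}|x_n-x_N|>Ct^3N^{1/4}\Big)\lesssim e^{-t}.\tag{5}$$
Put $q=p_c+tN^{-1/2}$. If $q\ge1$, the trivial bound $LN$ on the displacement suffices. Otherwise let $\mathbb Q$ give the labels independent laws, with constant densities on $[0,q]$ and on $(q,1]$, and with mass $p_c(1-\frac12N^{-1/2})$ on $[0,q]$.

Let $E$ be the event that, by step $2N$, the invasion has moved distance $t^3N^{1/4}$ within the $q$-cluster of one of its first $t\sqrt N$ $q$-launches. The event in (5) implies $E$. By (P2), $\mathbb Q(E)\lesssim te^{-ct^3}$.

The event $E$ depends on the first $2\Delta N$ revealed labels. Their likelihood ratio has $\mathbb Q$-second moment at most $e^{Ct^2}$. Cauchy–Schwarz proves (5).

Finally apply (5) at each $N'\le N$, with $t(N/N')^{1/20}$ in place of $t$, and add the increments. This proves both assertions about the radius. ∎

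## 4. Several invasions

Fix $0<\eta\le1/(200d)$, and put $\gamma=20d\eta\le1/10$. An *envelope* is a function $t:[1,\infty)\to[1,\infty)$ with $t(a)/t(b)\le\max(a/b,b/a)^\eta$. Step $n$ of an invasion is *tame* if
$$\ell_j\le p_c+t(j)j^{-1/2}\quad\text{and}\quad|x_j-x_1|\le t(j)j^{1/4}\qquad\text{for all }2\le j\le n.$$
Put $\omega(z)=t(\langle z\rangle^4)^{5d}$. This weight varies at most like a power with exponent $\gamma$. Therefore, for $i,j\in\{2,4\}$ with $i+j\le6$,
$$(\omega k_i)*k_j\lesssim\omega k_{i+j},\qquad(\omega k_i)*(\omega k_j)\lesssim\omega^2k_{i+j}.$$
Constants in this section may depend on $\eta$, but not on the envelope.

**Lemma 4.1.** *Run the invasion from $0$ in any subgraph of $G$. Let $g_N(u)$ be the probability that $u$ is invaded at a tame step $n\le N$. Let $g(u)$ be the probability that $u$ lies in the critical cluster of a vertex invaded at a tame step. Then, with $\varepsilon_N=t(N)N^{-1/2}$,*
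$$g\lesssim\omega k_4,\qquad\sum_N\varepsilon_Ng_N\lesssim\omega k_2.$$

*Proof.* It suffices to prove uniform bounds with a finite time horizon. A tame launch at a step in $(N/2,N]$ uses an edge with label in $(p_c,p_c+C\varepsilon_N]$. That label was unrevealed when the inner end of the edge was invaded. So the expected number of such launches at $v$ is $\lesssim\varepsilon_N\sum_{w\sim v}g_N(w)$. Summing over the clusters of the launches gives
$$g\lesssim k_2+\sum_N\varepsilon_N\,g_N*k_2.\tag{6}$$
Moreover $g_N\le g$, $\sum_ug_N(u)\le N$, and $g_N$ vanishes outside $B(0,t(N)N^{1/4})$.

Put $f(u)=t(\langle u\rangle^4)^{4d}k_4(u)$. By (6) and the finite horizon, $K=\sup g/f$ is finite. Fix $u$. Let $N_*$ be least with $t(N_*)N_*^{1/4}\ge|u|/2$, and put $t_*=t(N_*)$. Then
$$N_*^{1/4}\lesssim\langle u\rangle\lesssim t_*N_*^{1/4},\qquad t_*\lesssim t(\langle u\rangle^4)^2.$$
The terms $N<N_*$ of (6) total $\lesssim t_*\sqrt{N_*}\,k_2(u)\lesssim f(u)$.

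For $N\ge N_*$, define increasing radii by $r_N^2=a\,\varepsilon_N^{-1}(N_*/N)^\eta$, where $a$ is a small constant. If $r_{N_*}<1$, then $\langle u\rangle\lesssim t_*^{3/2}$, and so $g(u)\le1\lesssim f(u)$. Otherwise split the convolution at distance $r_N$ from $u$:
$$(g_N*k_2)(u)\lesssim Kf(u)\,r_N^2+Nr_N^{2-d}.\tag{7}$$
Here we used that $f(v)\lesssim f(u)$ for $|v|\ge|u|/2$, and that $\sum_{|v|\le|u|}f(v)\lesssim\langle u\rangle^df(u)$.

For small $a$, the first terms in (7) contribute at most $Kf(u)/2$ to the bound on $g(u)$. The contributions of the second terms decrease geometrically in $N$, and total
$$\lesssim t_*^{d/2}N_*^{1-d/4}\lesssim t_*^{2d}k_4(u)\lesssim f(u).$$
Hence $K\le K/2+C$, which proves the first bound. For the second,
$$\sum_N\varepsilon_Ng_N(u)\le g(u)\sum_{N\ge N_*}\varepsilon_N\lesssim g(u)\,t_*^3\langle u\rangle^{-2}.\qquad∎$$

### Conditioning on an explored set

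From now on, an exploration records the accepted edges and their labels, and whether a given $p$-cluster has been exhausted. Afterwards we reveal all labels inside the finite explored set $W$. The outcome imposes only individual lower bounds on the remaining labels.

These labels are therefore conditionally independent. They are uniform on $[0,1]$ for edges not touching $W$, and uniform on $(s_e,1]$ for edges $e$ leaving $W$, with known thresholds $s_e$. Call $W$ *sealed* if every $s_e\ge p_c$.

Given a sealed $W$, a *trial* for a pair $(a,b)$ consists of two explorations.

1. Run the invasion from $a$ to a stopping time, and complete its current critical cluster. Call the result $V$.
2. Run the invasion from $b$ until it first enters $W\cup V$.

The trial *succeeds* if the stopping time is a tame step, $V\cap W=\emptyset$, and the second invasion enters at a vertex of $V$ at a tame step. After a success, the enlarged explored set is again sealed.

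**Lemma 4.2.** *Conditionally on a sealed $W$, the following hold.*

*(a) The invasion from $a$ first enters $W$ at $w$, at a tame step, with probability $\lesssim(\omega k_2)(w-a)$.*

*(b) A trial for $(a,b)$ succeeds with probability $\lesssim(\omega^2k_6)(a-b)$.*

*Proof.* Part (a) is trivial if $a\in W$. Otherwise, before entering, the invasion agrees with the invasion in $G\setminus W$. The latter is independent of the edges leaving $W$. Each such edge has label at most $p_c+C\varepsilon_N$ with probability $O(\varepsilon_N)$. So (a) follows from the second bound of Lemma 4.1.

For (b), apply (a) to $W\cup V$, sum over $w\in V$, and use the first bound of Lemma 4.1. ∎

### Proof of (1)

If $\mathcal N(0,x)<j$, there are $i\le j$ pairs $(a_l,b_l)$ with the following properties. We have $a_1=0$ and $b_i=x$, the vertex $b_l$ is adjacent to $a_{l+1}$, each pair lies in one tree, and these $i$ trees are distinct.

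Fix such points. Put $D=\prod_l\langle a_l-b_l\rangle$, and use the envelope $t(n)=(Dn)^\eta$. Since $\xi_N\prec1$ and $\xi_N\lesssim N$, all steps of all $2i$ invasions are tame except with probability $O(D^{-d})$.

When they are tame, the event implies $i$ successive successful trials, provided the stopping times are a sufficiently large constant. Letting that constant tend to infinity, Lemma 4.2 bounds the probability of the event by $CD^{6-d+O(\gamma)}$. Summing over the intermediate points gives $C\langle x\rangle^{6j-d+O(\gamma)}$. As $\gamma$ is arbitrarily small, (1) follows. ∎

In particular, $\sup\mathcal N\ge\lfloor(d-1)/6\rfloor$ almost surely. By lattice symmetry, $0$ and $e_1$ also lie in different trees with positive probability.

## 5. Joining any two trees

Put $J=\lceil d/6\rceil$ if $d\ne12$, and $J=3$ if $d=12$. Fix $x\neq y$. Suppose, for a contradiction, that $\mathcal B=\{\mathcal N(x,y)\ge J\}$ has positive probability. Choose events $\mathcal B_r$, determined by the labels inside $B(0,r)$, with $\mathbb P(\mathcal B\triangle\mathcal B_r)\to0$. It suffices to prove that
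$$\mathbb P(\mathcal B_r,\ \mathcal N(x,y)<J)\ge c\tag{8}$$
for all large $r$, with $c>0$ independent of $r$.

We work at a dyadic scale $R$, which tends to infinity with $r$ fixed. Constants may depend on $x$, $y$ and $\mathbb P(\mathcal B)$, but not on $r$ or $R$. Take $\gamma=1/10$ and the envelope
$$t(n)=T\min\{n,\ \max(n/R^4,R^4/n)\}^\eta .$$
Then $\omega(z)\asymp\min(\langle z\rangle,R/\langle z\rangle)^{1/10}$ for $|z|\lesssim R$. In particular the weight is bounded both at scale 1 and at scale $R$.

Put $\tilde\phi_A=(\omega k_2)*1_A$. Let $\Theta=\max(1,R^{12-d})$ for $d\ne12$, and $\Theta=R$ for $d=12$. Summing over dyadic shells gives
$$\sum_{|z|\le CR}(\omega^2k_6)(z)^2\lesssim\Theta.\tag{9}$$

### 5.1 Arms and classes

Let $p=p_c-R^{-2}$, and call a $p$-cluster *large* if it has at least $\delta R^4$ vertices. For a vertex $u$ we define the following objects.

- The *head* $H(u)$ is the first large $p$-cluster invaded from $u$.
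- The *arm* $U(u)$ is the set invaded up to the completion of the head. It is *tame* if it is finite and its last step is tame.
- The *sink* $S(u)$ is the critical cluster containing $H(u)$.
- $V(u)=U(u)\cup S(u)$ is the set invaded up to the completion of the sink.

After an arm is explored, all thresholds on its boundary are at least $p$. Those on the boundary of its head are exactly $p$.

Two vertices are in the same *class* if they have the same sink. Each class lies in one tree.

**Lemma 5.1.** *If $V(u)\cap V(v)\ne\emptyset$, then $S(u)=S(v)$.*

*Proof.* Let $\mathcal S$ be the union of the critical clusters that contain a large $p$-cluster. Let $A,A'$ be the parts of the two invasions before they enter $\mathcal S$. The claim is immediate unless $A\cap A'\ne\emptyset$.

In that case contract $\mathcal S$ to one vertex $z$. By the cut property, both invasion trees, including their entry edges into $z$, lie in the minimal spanning tree of the finite graph on $A\cup A'\cup\{z\}$. Two different entry edges would create a cycle. ∎

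### 5.2 Pairs of arms

Write $u'=u+e_1$. We consider the pairs $(u,u')$, and also the pair $(x,y)$ with $x$ in the role of $u$. A pair with arms $U,U'$ is *good* if the following conditions hold.

- **(G1)** Both arms are tame, lie in $B(u,MR)$, and have size and energy at most $MR^4$.
- **(G2)** The arms are disjoint, and no open edge joins them.
- **(G3)** Each arm, with its head $H$, satisfies $\sum_{a\in H}\phi_{U\setminus H}(a)\le R^{3.9}$. Also $\sum_{a\in U}\phi_{U'}(a)\le R^{3.9}$.
- **(G4)** $\sum_{v\in B(u,20JMR)}\tilde\phi_U(v)\tilde\phi_{U'}(v)\le M'\Theta$.

**Lemma 5.2.** *For every $\zeta>0$ there are $\delta,T,M,M'$ such that, for all large $R$, the probability that the two vertices lie in different trees and the pair is not good is at most $\zeta$.*

*Proof.* By Proposition 3.2, some step fails to be tame with probability $\lesssim\sum_Nt(N)^{-c}\lesssim T^{-c}$. Also $m_{R^4}(p)\le M_1R^2$ with probability close to one if $M_1$ is large.

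Consider the first $M_1R^2$ invaded $p$-clusters $\mathcal C$. By Lemma 2.2, $\sum\min(|\mathcal C|,\delta R^4)$ has mean $\lesssim M_1\sqrt\delta R^4$. The probability that one of them has more than $M_2R^4$ vertices is $\lesssim M_1M_2^{-1/2}$.

Take $\delta$ small and $M_2$ large. With probability close to one, a large cluster is then entered by step $R^4$ and completed by step $(M_2+1)R^4$. Proposition 3.2 now gives (G1) for large $M$. It also gives the first part of (G3), since $4\cdot17/18<3.9$.

Vertices in different trees satisfy (G2). Explore $V(u)$ first, and then the second invasion in its complement. By Lemma 4.1, the probability that the arms are tame, lie in different trees, and contain $a$ and $b$ respectively is
$$\lesssim(\omega k_4)(a-u)\,(\omega k_4)(b-u).$$
On the event that (G1) holds and the trees differ, the last sum in (G3) therefore has expectation $O(R^{3.2})$. The sum in (G4) has expectation $O(\Theta)$, by (9). Markov's inequality completes the proof. ∎

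Fix the parameters so that $\zeta$ is much smaller than both $\mathbb P(\mathcal B)$ and the probability that $0$ and $e_1$ lie in different trees.

### 5.3 Constructing chains

Put $\Lambda=B(0,10JMR)$, and $Q_i=B(10iMRe_1,R)$ for $1\le i<J$. For $\mathbf u\in Q_1\times\dots\times Q_{J-1}$, set $u_0'=x$ and $u_J=y$.

Call $\mathbf u$ a *chain* if all its $2J$ arms are tame, $u'_{i-1}$ and $u_i$ are in the same class for each $i\le J$, and these $J$ classes are distinct. The existence of a chain implies $\mathcal N(x,y)<J$.

Let $E_{\mathbf u}$ be the event that $\mathbf u$ is a chain and that the sets $V_i=V(u'_{i-1})\cup V(u_i)$ satisfy
$$\sum_{v\in\Lambda}\tilde\phi_{V_i}(v)\le KR^6,\qquad\sum_{v\in\Lambda}\tilde\phi_{V_i}(v)\tilde\phi_{V_j}(v)\le K\Theta\quad(i\ne j).\tag{10}$$

**Proposition 5.3.** *There is a constant $K$ such that, for large $r$, for $R\ge R_0(r)$, and for all $\mathbf u$,*
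$$R^{J(6-d)}\lesssim\mathbb P(E_{\mathbf u}\cap\mathcal B_r)\le\mathbb P(E_{\mathbf u})\lesssim R^{J(6-d)}.$$

*Proof.* By Lemma 5.1, a chain yields $J$ successive successful trials, with the ends of the arms as stopping times. Lemma 4.2 gives the upper bound.

For the lower bound, require that $\mathcal B_r$ occurs and that $(x,y)$ and all pairs $(u_i,u_i')$ are good. Require also that no open edge joins $U(x)$ to $B(0,r)\setminus U(x)$, and likewise for $y$. This last condition fails only if a critical cluster of size at least $\delta R^4$ meets $B(0,r)$, which has probability $o(1)$.

The requirements on different pairs depend on disjoint boxes. By Lemma 5.2, they all hold with probability bounded below. Reveal the arms, and all labels inside the union $W$ of the arms and $B(0,r)$.

Start with the pieces $V_i=U(u'_{i-1})\cup U(u_i)$. They satisfy (10) for some constant. For two arms of the same pair, the second bound is (G4). For arms of different pairs, it follows from their separation. By (G3) and separation, we also have
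$$\sum_{a\in V_j}\phi_{V_i}(a)\lesssim R^{3.9}\qquad(i\ne j).\tag{11}$$

We now enlarge the pieces one at a time to unions of complete critical clusters. Each step will succeed with conditional probability $\gtrsim R^{6-d}$. With larger constants, it will preserve (10), and also (11) for every $j$ not yet treated. No open edge will join a piece to the rest of the explored set.

Consider step $i$. Let $W$ be the current explored set, and let $H,H'$ be the two heads in $V_i$. An edge leaving $W$ is open with conditional probability

- $\asymp R^{-2}$ if it starts in $H\cup H'$;
- $\lesssim R^{-2}$ if it starts in an untreated piece;
- $0$ if it starts in a treated piece.

By (G1) and Lemma 2.1(b),
$$\sup\phi_{V_i}\le\sup\,(k_4*1_{V_i})\lesssim R^{16/9}.\tag{12}$$

**Connecting the heads.** Let $Y$ count the pairs $(e,e')$ of open edges, from $H$ and from $H'$ respectively to $W^c$, whose outer ends are joined by an open path in $W^c$. Clearly $\mathbb EY\lesssim R^{6-d}$.

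For the reverse bound, take $H_*$ and $H'_*$ from Lemma 2.1(a), and consider unconditioned critical percolation. We have
$$\sum_{a\in H_*,\,b\in H_*'}\tau_{p_c}(a-b)\gtrsim R^{10-d}.$$
By BK and (2), connections passing through $W\setminus(H\cup H')$ contribute
$$\lesssim R^{6-d}\Big(\sum_{a\in H}\phi_{W\setminus H}(a)+\sum_{b\in H'}\phi_{W\setminus H'}(b)\Big)=o(R^{10-d}).$$
Here we used (G3), (11), the separation of the two arms, and (12) for the box $B(0,r)$.

Every other connection contains a subpath from $H$ to $H'$ with interior in $W^c$. Apply BK and sum over $a$ and $b$. Since $\phi_{H_*}$ and $\phi_{H'_*}$ are bounded, we obtain
$$\sum_{e,e'}\mathbb P_{p_c}(\text{the outer ends of }e,e'\text{ are connected in }W^c)\gtrsim R^{10-d}.$$
Hence $\mathbb EY\gtrsim R^{6-d}$.

Suppose that $(e,e')$ is counted, with path $\pi$, and that $Y\ge2$. Then either a second connection is disjoint from $\pi$, or a third open edge $e''$ leaving $H\cup H'$ is joined to $\pi$. In the BK bound, the first case costs an extra factor $O(R^{6-d})$. By (2) and (12), the second costs an extra factor
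$$\lesssim R^{-2}\sum_{e''}[k_4(e''-e)+k_4(e''-e')]\lesssim R^{-2/9},$$
where edges are identified with their outer ends. Thus $\mathbb E[Y;Y\ge2]=o(R^{6-d})$, and so $\mathbb P(Y\ge1)\gtrsim R^{6-d}$.

**Controlling the new vertices.** Let $D$ be the set of vertices of $W^c$ joined to $V_i$ by an open path that otherwise lies in $W^c$. Suppose $Y\ge1$ and $w\in D$. Then $w$ is either joined to the path $\pi$, or joined to $V_i$ disjointly from it. So BK and (2) give
$$\mathbb P(Y\ge1,\ w\in D)\lesssim R^{6-d}\psi(w),\qquad\psi=(R^{-2}k_2+R^{-4}k_4)*1_{V_i}.\tag{13}$$

On $\Lambda$ and its neighbours, $\psi\lesssim R^{-2}\phi_{V_i}$. The edges from $W^c$ to $W\setminus V_i$ are independent of $(Y,D)$. By (11) and (12), the probability that $Y\ge1$ and an open edge joins $D$ to $W\setminus V_i$ is
$$\lesssim R^{6-d}\big(R^{-4}R^{3.9}+r^dR^{-2/9}\big)=o(R^{6-d}).$$
Discard this event, and condition on the remainder of $\{Y\ge1\}$. Convolve (13) with $k_2$ and with $\omega k_2$. Since $R^{-2}k_4+R^{-4}k_6\lesssim k_2$ at distances $O(R)$, the conditional means satisfy
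$$\mathbb E\phi_D(v)\lesssim\phi_{V_i}(v),\qquad\mathbb E\tilde\phi_D(v)\lesssim\tilde\phi_{V_i}(v)\qquad(v\in\Lambda).$$
By Markov's inequality, with conditional probability at least $1/2$, replacing $V_i$ by $V_i\cup D$ increases all the required sums in (10) and (11) by at most a constant factor. Make this replacement, and add $D$ to $W$. This completes step $i$.

After $J$ steps the pieces are disjoint unions of complete critical clusters. They equal $V(u'_{i-1})\cup V(u_i)$, and the two heads in each piece are connected. Thus $E_{\mathbf u}\cap\mathcal B_r$ occurs. ∎

### 5.4 Counting chains

Let $X$ be the total number of chains. Condition on the exploration of $V_1,\dots,V_J$, on the event $E_{\mathbf u}$. The union of these sets is sealed. We do not condition on $\mathcal B_r$ here. Call the $J$ classes of $\mathbf u$ *old*.

A *segment of length $m$* is a sequence $v_1,\dots,v_m$, taken from $m$ consecutive boxes $Q_l$, such that:

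- all the arms of the $v_l$ and $v_l'$ are tame;
- $v_1$ and $v_m'$ lie in different old classes;
- for $l<m$, the vertices $v_l'$ and $v_{l+1}$ share a class, and these classes are distinct and not old.

Let $Z_m$ count these segments. Every chain begins and ends in an old class, so it splits into segments at its old classes. Therefore
$$X\le\sum_{m_1+\dots+m_s=J-1}Z_{m_1}\cdots Z_{m_s}.\tag{14}$$

To test a segment, run the invasion from $v_1$ until it enters the explored set. Then perform the trials for $(v_l',v_{l+1})$. Finally run the invasion from $v_m'$. By Lemma 5.1, none of these explorations enters a piece belonging to a different class. Lemma 4.2 bounds the conditional probability of the segment by
$$CR^{(m-1)(6-d)}\sum_{i\ne j}\tilde\phi_{V_i}(v_1)\,\tilde\phi_{V_j}(v_m).$$
By (10), the conditional mean of $Z_m$ is $\lesssim b_m$, where
$$b_1=\Theta,\qquad b_m=\max(1,R^{6(m+1)-d})\quad(m\ge2).$$

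If $d\ne12$, then $b_m=1$ for $m<J-1$, and $b_{J-1}=R^{6J-d}$. If $d=12$, then $b_1^2\le b_2=R^{6J-d}$. Apply Markov's inequality to each $Z_m$ separately, and use (14). This shows that
$$\mathbb P(X>K'R^{6J-d}\mid E_{\mathbf u})\to0\quad\text{as }K'\to\infty,$$
uniformly in $R$ and $\mathbf u$. By both bounds of Proposition 5.3, we can fix $K'$ so that
$$\mathbb P(E_{\mathbf u}\cap\mathcal B_r,\ X\le K'R^{6J-d})\gtrsim R^{J(6-d)}.$$
Summing over the $\asymp R^{(J-1)d}$ choices of $\mathbf u$ gives
$$\mathbb P(\mathcal B_r,\ X\ge1)\ \ge\ \frac{\mathbb E[X;\ \mathcal B_r,\ X\le K'R^{6J-d}]}{K'R^{6J-d}}\ \gtrsim\ \frac{R^{(J-1)d+J(6-d)}}{R^{6J-d}}=1.$$
This is (8), and Theorem 1 is proved. ∎

## 6. The Poisson forest

In this section distances are Euclidean. Consider the Gilbert graph, in which Poisson points at distance at most 1 are joined, and let $\lambda_c$ be its critical intensity. For sufficiently large $d$, the following facts are known.

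- $\theta(\lambda_c)=0$ and $\chi(\lambda_c-\varepsilon)\lesssim1/\varepsilon$ [HHLM].
- $\theta(\lambda_c+\varepsilon)\gtrsim\varepsilon$ for small $\varepsilon$ [LPZ].
- $\tau_{\lambda_c}\lesssim k_2$ [DL].

We also use the Mecke formula and the continuum BK inequality (see [HHLM]). Fix such a dimension $d\ge45$.

Lemma 2.2 holds for small $\varepsilon$, with the intensity as parameter. In its proof one explores unit balls instead of edges, at an entropy cost $O(\varepsilon^2)$ per unit volume. Subgraphs are replaced by restrictions to Borel sets, and thinning deletes points instead of edges.

By scaling, let the Poisson process $\Pi$ have intensity $\lambda_c$. Invade from an added point, and keep the notation $x_n,A_n,\ell_n$. Write $A^s$ for the closed $s$-neighbourhood of $A$. The region explored by step $n$ is
$$D_n=\bigcup_{j<n}A_j^{\ell_{j+1}}.$$
We have $\Pi\cap D_n\subset A_n$. Given $x_1,\dots,x_n$, the process is still Poisson outside $D_n$.

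**Lemma 6.1.** *$\mathbb P(\ell_{n+1}>1+n^{-2/5})$ decays faster than every power of $n$.*

*Proof.* Put $\varepsilon=n^{-0.4}$, $\delta=n^{-0.45}$ and $q=1+\varepsilon$. Outside an event of superpolynomially small probability, the first $n$ steps have length at most $n$, and each unit lattice cube contains at most $n^{0.01}$ points of $A_n$. Indeed, a first longer step would produce an empty ball of diameter $n$ within distance $2n^2$ of the start. Both assertions then follow from Poisson tails and a union bound.

Let $E$ be the event that these two properties hold and $\ell_{n+1}>q$. On $E$,
$$\sup_z\sum_{a\in A_n}k_2(z-a)\lesssim n^{0.01+2/d}\le\delta^2n.$$

Colour each point of $\Pi$ blue with probability $(1+\delta)/q^d$, and red otherwise. With connection radius $q$, the blue process is a rescaling of the Gilbert graph of intensity $(1+\delta)\lambda_c$. The red intensity is $\gtrsim\varepsilon$. Let $\mathcal I$ be the union of the infinite blue clusters, and put $D=D_n\cup A_n^q$.

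Condition on $x_1,\dots,x_n$ and on $E$. The coloured process outside $D$ is Poisson, and it determines $\mathcal I$. Let $h(z)$ be the conditional probability that $z\in\mathcal I^q$.

In an unconditioned blue process, an infinite path from $a\in A_n$ has a last point in $D$, and that point is not $a$. Mecke's formula, BK and Lemma 2.2 give
$$\delta\lesssim\int_D\big(k_2(a-z)+\delta^2\big)\,h(z)\,dz.$$
Summing over $a$ gives $\int_Dh\ge2s$, where $s=c/\delta$. Since $\operatorname{vol}D\lesssim n^{d+1}$,
$$\mathbb P\big(E,\ \operatorname{vol}(D\cap\mathcal I^q)\ge s\big)\gtrsim n^{-d-1}\,\mathbb P(E).$$

On $E$, the set $A_n$ is disjoint from $\mathcal I^q$. Deleting all red points in $\mathcal I^q$ therefore leaves $D$ unchanged. Moreover, $D\cap\mathcal I^q$ contains no red point. Given all the undeleted points and their colours, the deleted points form a Poisson process on $\mathcal I^q$ of intensity $\gtrsim\varepsilon$. So the left side is at most $e^{-c\varepsilon s}\le e^{-c'n^{0.05}}$. ∎

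Now call step $n$ *tame* if $\ell_j\le1+Tj^{-2/5}$ for all $2\le j\le n$. By Lemma 6.1 and Borel–Cantelli, all steps are tame with probability tending to one as $T\to\infty$. Fix $T$, put $b=1+T$, and allow constants to depend on $T$.

Invade from an added point $o$, using the restriction of $\Pi$ to an arbitrary Borel set $\Omega$. For $u\in\mathbb Z^d$, let $g_N(u)$ be the expected number of tame steps $n\le N$ with $x_n\in o+u+[0,1)^d$. Let $g=\sup_Ng_N$.

**Lemma 6.2.** *Uniformly in $\Omega$ and $o$, we have $g(u)\lesssim\langle u\rangle^{-d/7}$ and $\|g\|_{8/7}\lesssim1$.*

*Proof.* We may again work with a finite time horizon. Given the past, the density of $x_n$ at $v\in\Omega\setminus D_{n-1}$ is $\lambda_c\,\mathbb P(v\in D_n\mid\text{past})$.

The sets $D_n\setminus D_{n-1}$ are disjoint. A tame step $n\in(N/2,N]$ with $\ell_n>1$ lands in a shell of volume $O(N^{-2/5})$ around an earlier tame point. So the expected number of these launches in cube $v$ is
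$$\lesssim N^{-2/5}\sum_{|w-v|\le C}g_N(w).$$
Each launch is followed by a cluster conditionally dominated by a critical one. As in (6),
$$g\lesssim k_2+\sum_NN^{-2/5}\,g_N*k_2.\tag{15}$$
Also $g\le1+\lambda_c$, $\|g_N\|_1\le N$, and $g_N$ is supported in $B(0,CN)$. We split the convolutions at radius $r_N=N^{1/6}$.

Let $K=\sup_u\langle u\rangle^{d/7}g(u)$. The terms with $N\le c|u|$ contribute $\lesssim\langle u\rangle^{13/5-d}$. As in (7), the others contribute
$$\lesssim\sum_{N>c|u|}\big(K\langle u\rangle^{-d/7}N^{-1/15}+N^{14/15-d/6}\big).$$
For large $|u|$ the total is at most $(K/2+C)\langle u\rangle^{-d/7}$. Since $g$ is bounded, $K\lesssim1$.

For the norm, note that $k_2\in\ell^{8/7}$ and $\|k_21_{\{|\cdot|>r\}}\|_{8/7}\lesssim r^{2-d/8}$. Young's inequality applied to (15) gives
$$\|g\|_{8/7}\lesssim N_0+\sum_{N>N_0}\big(N^{-1/15}\|g\|_{8/7}+N^{14/15-d/48}\big).$$
The last series converges because $d\ge45$. Taking $N_0$ large absorbs the term containing $\|g\|_{8/7}$. ∎

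### Proof of Theorem 2

Consider the invasion from $x$ in $\Pi\cup\{x\}$, and the invasion from $y$ in $\Pi\cup\{y\}$. Condition on the first $n$ steps from $x$, and suppose that they are tame. Then $D_n\subset A_n^b$.

Tame steps have length at most $b$. So a tame invasion from $y$ agrees with the invasion in $(\Pi\setminus D_n)\cup\{y\}$, up to and including its first visit to $A_n^{2b}$. By Lemma 6.2, such a visit has conditional probability
$$\lesssim\sum_{a\in A_n}\langle a-y\rangle^{-d/7}.$$
Average over the first invasion and let $n\to\infty$. The probability that both invasions are tame and come within distance $2b$ of each other is
$$\lesssim\sum_ug(u)\,\langle u+x-y\rangle^{-d/7},$$
where $g$ corresponds to $\Omega=\mathbb R^d$. This tends to zero as $|x-y|\to\infty$, because $g\in\ell^{8/7}$ and $\langle\cdot\rangle^{-d/7}\in\ell^8$.

If both invasions are tame and stay more than $2b$ apart, they are also the invasions in $\Pi\cup\{x,y\}$, and they are disjoint. Then $x$ and $y$ lie in different trees, by the criterion of [LPS] applied to the Delaunay graph. Letting $T\to\infty$ gives
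$$\mathbb P\big(x,y\text{ lie in the same tree of }\Pi\cup\{x,y\}\big)\longrightarrow0\qquad(|x-y|\to\infty).$$

By Mecke's formula, the expected number of ordered pairs of points of $\Pi\cap B(0,R)$ lying in a common tree is $o(R^{2d})$. If there are at most $j$ trees, this number is at least $|\Pi\cap B(0,R)|^2/j$. So that event has probability zero for every finite $j$. ∎
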